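\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\nrm}[1]{\left\| #1 \right\|}
\newcommand{\hex}[1]{\left\| #1 \right\|_{\rm hex}}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\dd}{\mathfrak d}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{The Read--Shockley Law for Grain Boundaries in the Phase Field Crystal Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the two-dimensional phase field crystal energy obeys the Read--Shockley law for low angle grain boundaries, with the exact constant. The parameters are fixed in an explicit part of the hexagonal phase, close to onset. On large periodic domains, the excess energy of a polycrystal with misorientations of order $\theta$, normalized by $\theta|\log\theta|$ times the side length, is shown to $\Gamma$-converge to a crystalline total variation of the orientation. Its coefficient is $Ya_0/8\pi$, where $Y$ is the Young modulus and $a_0$ the lattice spacing of the ground state. Nothing is assumed about the density field beyond its mean and its energy. In particular, the lattice, the elastic energy and the quantization of Burgers vectors are derived, and defects may be of any type and arbitrarily close together.
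\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{THE READ--SHOCKLEY LAW}{GRAIN BOUNDARIES IN THE PFC MODEL}

\section{Introduction}

The phase field crystal (PFC) model \cite{elder04,elder02} assigns to a density field $\phi$ the energy
\begin{equation}\label{energy}
E(\phi)=\int_\Omega\Big\{\frac14\phi^4+\frac{1-\epsilon}{2}\phi^2-|\nabla\phi|^2+\frac12(\Delta\phi)^2\Big\}\,dx .
\end{equation}
Here $\Omega$ is a flat two-dimensional torus, and the mean of $\phi$ has a prescribed value $m$. The field evolves by
\begin{equation}\label{mpfc}
\beta\partial_{tt}\phi+\partial_t\phi=\Delta\,\delta_\phi E ,
\end{equation}
which is the PFC equation if $\beta=0$ and the modified (MPFC) equation \cite{stefanovic06} if $\beta>0$. Baskaran, Lowengrub, Wang and Wise \cite{blww} proved second order convergence of an energy stable scheme for (\ref{mpfc}). Such schemes are built to simulate polycrystals. However, (\ref{energy}) contains no lattice, no elastic tensor and no dislocations, and it has to be shown that it gives a polycrystal the right energy.

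The standard test is the law of Read and Shockley \cite{rs}. For a triangular lattice, it says that a grain boundary with normal $\nu$ and small misorientation $\theta$ has energy per unit length
\begin{equation}\label{RS}
\frac{Ya_0}{8\pi}\hex{\nu}\,\theta|\log\theta|\,\big(1+o(1)\big).
\end{equation}
Here $Y$ is the two-dimensional Young modulus, $a_0$ is the lattice spacing, and $\hex{\cdot}$ is the norm whose unit ball is the convex hull of the six nearest neighbor unit vectors. Agreement of simulations with this law was one of the original arguments for the model \cite{elder04,elder02}. The goal of this paper is to prove (\ref{RS}) for the energy (\ref{energy}). We assume throughout that
\begin{equation}\label{range}
m=b\sqrt\epsilon,\qquad b>0,\qquad \frac3{17}<b^2<\frac{15}{37},
\end{equation}
and that $\epsilon>0$ is sufficiently small, depending only on $b$. The sign of $m$ is immaterial, and $b^2=15/37$ is the melting line of the one-mode approximation. We keep $\epsilon$ fixed as $\theta\to0$. The main result, Thm.~\ref{thm-main}, is a $\Gamma$-convergence theorem, with compactness, for arbitrary low angle polycrystals.

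Earlier rigorous work on (\ref{RS}) starts from models in which elasticity and Burgers vectors are postulated. For a geometrically nonlinear model of this kind, Lauteri and Luckhaus \cite{ll} proved upper and lower bounds of order $\theta|\log\theta|$. Fortuna, Garroni and Spadaro \cite{fgs} obtained a sharp interface limit whose density satisfies such bounds. Fanzon, Palombaro and Ponsiglione \cite{fpp} derived an anisotropic total variation of the rotation from linear elasticity with well separated dislocations. Giuliani and Theil \cite{gt} computed the energy of a prescribed dislocation wall in a lattice model. Separation of dislocations was removed, in other regimes of linear elasticity, in \cite{dgp,ginster}. For atomistic energies, polycrystal limits are known for rigid interactions \cite{fks,kz}, which allow no elastic strain. For (\ref{energy}) itself, there are criteria for minimality of the constant state \cite{scn} and computer-assisted constructions of steady grain boundaries in small boxes \cite{mcl}. We know of no earlier derivation of (\ref{RS}), with matching constants, from a rotation invariant microscopic energy.

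There are two main difficulties. First, we must bound $E$ from below by the exact elastic energy of a field that may contain arbitrary defects. We write the quartic term as a sum of squares, using the classical fact that four planar unit vectors with zero sum form a rhombus. We then calibrate the energy near each point by a strained crystal, and glue the calibrations with a partition of unity. As a preliminary, this shows that the crystal is the ground state. Local comparison with a reference lattice, and null Lagrangians, play a similar role in the crystallization proofs for point particles in \cite{ms,theil}.

Second, the energy does not keep dislocations apart, and it controls only the symmetric part of the strain. We linearize on cells slightly larger than the dislocation spacing, by a rigidity estimate in the spirit of \cite{msz}. The ball constructions of \cite{dgp,ginster} are replaced by a decomposition in frequency and an entropy bound on how often clusters of dislocations can merge.

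In Sec.~\ref{sec-crystal} we construct the crystal and state the elastic energy inequality. In Sec.~\ref{sec-main} we prove the Read--Shockley law, and Sec.~\ref{sec-concl} has concluding remarks. App.~\ref{app-tools} contains two facts about the Helmholtz equation, and App.~\ref{app-elastic} the proof of the elastic energy inequality.

\section{The Crystal and its Properties}\label{sec-crystal}

We write $\av$ for the mean of a periodic function, $R_\alpha$ for the rotation by $\alpha$, $J=R_{\pi/2}$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. For a matrix field, $(\curl B)_i=\partial_1B_{i2}-\partial_2B_{i1}$, so that $\curl(\alpha J)=-\nabla\alpha$. We fix a smooth radial mollifier $\rho\ge0$ supported in the unit disc, and set $\rho_\lambda=\lambda^{-2}\rho(\cdot/\lambda)$.

\subsection{Rescaling and Strained Crystals}

Set $\delta=\sqrt\epsilon$, $\phi=m-\delta w$ and $\LL=1+\Delta$. If $\av w=0$, then up to a constant multiple of $|\Omega|$,
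\[
E(\phi)=\delta^4\int_\Omega\frac{(\LL w)^2}{2\delta^2}+P(w),\qquad P(w)=-\frac a2w^2-bw^3+\frac14w^4,
\]
where $a=1-3b^2$. Condition (\ref{range}) says exactly that
\begin{equation}\label{param}
a=(6-9\tau)A^2,\qquad b=\tfrac32(1+\tau)A,\qquad\mbox{with } A>0,\quad 0<\tau<\tfrac32 .
\end{equation}
Explicitly, $A=(3b+\sqrt{15-36b^2})/15$. Fix unit vectors with $k_1+k_2+k_3=0$, and put $U(x)=2A\sum_j\cos(k_j\cdot x)$. Until the end of Thm.~\ref{thm-elastic}, and in the appendices, $o(1)$ refers to $\delta\to0$, and $C,c$ are independent of $\delta$, while $C_\delta$ is not. No constant depends on $\Omega$.

\begin{lemma}\label{lem-crystal}
For small $\delta$ there are $\kappa=1+o(1)$, $\mu=O(1)$ and a smooth function $W$ of mean zero with the following properties.
\begin{enumerate}
\item[(i)] $W(\cdot/\kappa)$ is invariant under the rigid motions that preserve $U$, and tends to $U$ in every $C^k$. Also $\LL W=O(\delta^2)$ in every $C^k$.
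\item[(ii)] Let $\Lambda$ be the period lattice of $W$. For matrices $F$ near $SO(2)$ there is a smooth family of even $\Lambda$-periodic functions $V_F$, depending only on $FF^T$, with $V_I=W$. For each affine map $G(x)=Fx+c$, the function $W^G:=V_F\circ G$ solves the Euler--Lagrange equation of
\[
g(w):=\frac{(\LL w)^2}{2\delta^2}+P(w)-\mu w-g_* ,
\]
where the constant $g_*$ is fixed by $\av g(W)=0$.
\item[(iii)] The smooth function $\WW(F):=\av g(W^G)$ satisfies $\WW(R_\alpha(I+X))=\QQ(\sym X)+O_\delta(|X|^3)$. Here $\QQ(X)=\frac12\mathbb CX:X$ is an isotropic quadratic form on symmetric matrices, and
\[
\QQ(X)=\frac{3A^2}{2\delta^2}\Big(({\rm tr}\,X)^2+2|X|^2+o(1)|X|^2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Minimize $\av\{((1+\kappa^2\Delta)V)^2/2\delta^2+P(V)\}$ over $\kappa\in[0.9,1.1]$ and over mean zero $V$ with the symmetries of $U$. The minimum is at most $\av P(U)$. Write $V=tU+V'$, where $V'$ has frequencies of length at least $\sqrt3$. Then $t$ is bounded and $V'=O(\delta)$ in $H^2$. By Lem.~\ref{lem-sos}, $\av P(tU)=\av P(U)+\av|S(tU)|^2$, and $S(tU)=0$ only for $t=1$. Hence $t\to1$, and then $\kappa\to1$.

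By symmetry, $\delta^{-2}(1+\kappa^2\Delta)^2V+P'(V)$ is a constant $\mu$, which is bounded. Bootstrapping gives $V'=O(\delta^2)$ in every $H^k$. Criticality in $\kappa$ reads $\av(\Delta V\,(1+\kappa^2\Delta)V)=0$, so $1-\kappa^2=O(\delta^4)$. Thus $W=V(\kappa\,\cdot)$ satisfies (i).

We claim that $\av(\delta^{-2}(\LL\eta)^2+P''(W)\eta^2)\ge c\av\eta^2$ for even $\Lambda$-periodic $\eta$. Otherwise, letting $\delta\to0$, we obtain a nonzero even periodic $v$ with $\LL v=0$ and $2\av|S'(U)v|^2=\av(P''(U)v^2)\le0$. By Lem.~\ref{lem-helm}(iii), the periodic function $v$ is a directional derivative of $U$, hence odd. This is a contradiction. Now (ii) follows from the implicit function theorem.

The function $\WW$ depends on $FF^T$ and is invariant under rotation by $\pi/3$. Its first derivative at $I$ is therefore a multiple of the trace, and vanishes by the choice of $\kappa$. Its second derivative is isotropic, by the same symmetry. With $V$ frozen, the second order term is
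\[
2\delta^{-2}\av(X:\nabla^2W)^2+O(|X|^2)=4A^2\delta^{-2}\Big(\sum_j(k_j\cdot Xk_j)^2+o(1)|X|^2\Big).
\]
The mixed derivative in $X$ and $V$ is a multiple of $\delta^{-2}X:\nabla^2\LL W=O(|X|)$. By the claim, relaxing $V$ changes the second order term by $O(|X|^2)$. Finally, $\sum_j(k_j\cdot Xk_j)^2=\frac38(({\rm tr}\,X)^2+2|X|^2)$.
\end{proof}

The crystal is $\Phi:=m-\delta W$, and we denote its energy per unit area by $e_*$. Its lattice spacing and Young modulus are
\begin{equation}\label{young}
a_0=\frac{4\pi}{\sqrt3\,\kappa},\qquad Y=\delta^4Y_0,\qquad Y_0:=2\min\{\QQ(X):X_{11}=1\}.
\end{equation}
Thus $Y=8A^2\epsilon(1+o(1))$ as $\epsilon\to0$. The norm $\hex\cdot$ refers to $\Lambda$ from now on. We set $\EE(w)=\int_\Omega g(w)$, so that $E(\phi)-e_*|\Omega|=\delta^4\EE(w)$ when $\av\phi=m$.

\subsection{Local Fits and the Elastic Energy Inequality}

For a symmetric matrix $X$, let $\GG_X$ be the set of affine maps with linear part $R_\alpha(I+X)$ for some $\alpha$. Let $\Gamma\subset\GG_0$ be the group of rigid motions preserving $W$. Then $W^{\gamma G}=W^G$ for $\gamma\in\Gamma$. Define the bounded pseudodistance
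\[
|G-G'|_x=\min_{\gamma\in\Gamma}\big(|G(x)-\gamma G'(x)|+|\nabla G-\nabla(\gamma G')|\big).
\]
We always assume $|X|\le\eta_0$. The number $\eta_0=\eta_0(\delta)$ is so small that the objects attached to $\GG_X$, and their first two derivatives along $\GG_X$, obey the same bounds as for $X=0$. This is possible by continuity and compactness.

Since $U$ is analytic, its rigid motions form a compact embedded three-manifold $M$ in $L^1$ of the unit disc. The families $\{W^G:G\in\GG_X\}$ converge to $M$ in $C^1$ as $\delta\to0$. Hence, for $G\in\GG_X$ and $G'\in\GG_{X'}$,
\begin{equation}\label{bilip}
\begin{split}
|G-G'|_x&\le C\|W^G-W^{G'}\|_{L^1(B(x,1))}+C_\delta|X-X'|,\\
|W^G-W^{G'}|(x')&\le\langle x'-x\rangle\big(C|G-G'|_x+C_\delta|X-X'|\big).
\end{split}
\end{equation}

Let $w\in H^2(\Omega)$, let $X$ be a smooth field of symmetric matrices on $\Omega$, and put $N(t)=t^2+t^4$. Define
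\[
d_X(x)=\min_{G\in\GG_{X(x)}}\int_{B(x,2)}N(w-W^G),\qquad \DD_X=\int_\Omega d_X+C_\delta\nrm{\nabla X}_2^2 .
\]
Choose minimizers $G_x$ measurably, and compatibly with the periods of $\Omega$. For $X\equiv0$ we write $d$ and $g_x$, and $R^x$ for the linear part of $g_x$.

\begin{lemma}\label{lem-chain}
For every $z\in\RR^2$,
\[
\int_\Omega\Big\{|G_x-G_{x+z}|_x^2+N(w-W^{G_x})(x+z)\Big\}\,dx\le C\langle z\rangle^4\DD_X .
\]
\end{lemma}

\begin{proof}
If $|x-x'|\le1$, then (\ref{bilip}) gives
\[
|G_x-G_{x'}|_x^2\le C(d_X(x)+d_X(x'))+C_\delta|X(x)-X(x')|^2.
\]
Join $x$ to $x+z$ by $O(\langle z\rangle)$ equal steps. Moving the base point costs a factor $C\langle z\rangle$, so the Cauchy--Schwarz inequality bounds the first term. The same bound holds with base point $x+z$. For the second term, insert $W^{G_{x+z+z'}}$, average over $|z'|\le1$, and use (\ref{bilip}) and the boundedness of the crystals.
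\end{proof}

For $|z-x|\le1$, take the representative of $g_z$ that attains $|g_x-g_z|_x$. The \emph{strain} of $w$ is the bounded field
\begin{equation}\label{strain}
e(x)=-\sym\int t_{xz}\otimes\nabla\rho(z-x)\,dz,\qquad t_{xz}=(R^x)^T\big(g_z(x)-g_x(x)\big).
\end{equation}

\begin{theorem}\label{thm-elastic}
Let $\delta$ be small and $\nrm w_\infty\le\delta^{-3/4}$. Then $\EE(w)\ge c\int_\Omega d$. Moreover, for every smooth symmetric field $X$ with $\nrm X_\infty\le\eta_0$,
\begin{equation}\label{dual}
\begin{split}
\EE(w)\ge{}&\int_\Omega\big\{\mathbb CX:e-\QQ(X)\big\}-C_\delta\nrm X_\infty\big(\EE(w)+\nrm X_2^2\big)\\
&-C_\delta\nrm{\nabla X}_2\big(\nrm{\nabla X}_2+\nrm X_2+\EE(w)^{1/2}\big).
\end{split}
\end{equation}
\end{theorem}

The proof is in App.~\ref{app-elastic}. The next lemma removes the bound on $w$.

\begin{lemma}\label{lem-bounded}
Let $\delta$ be small. For each $w\in H^2(\Omega)$ there is $w'$ with $\nrm{w'}_\infty\le\delta^{-3/4}$ and $\EE(w')+\nrm{w-w'}_1\le\EE(w)$.
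\end{lemma}

\begin{proof}
Let $w'$ minimize the left side. Then $|\delta^{-2}\LL^2w'+P'(w')-\mu|\le1$. Test this on $\RR^2$ with $\varpi w'$, where $\varpi=\exp(-\langle\delta(x-x_0)\rangle)$. We have $|\nabla\varpi|+|\Delta\varpi|\le C\delta\varpi$ and $\int\varpi|\nabla w'|^2\le C\int\varpi(w'^2+(\LL w')^2)$. Young's inequality then gives, with $C$ independent of $\delta$,
\[
\int\varpi\big(\delta^{-2}(\LL w')^2+w'^4\big)\le C\int\varpi\le C\delta^{-2}.
\]
By interior $H^2$ estimates on $B(x_0,2)$, $|w'(x_0)|\le C\delta^{-1/2}$.
\end{proof}

\begin{corollary}
If $\av\phi=m$, then $E(\phi)\ge e_*|\Omega|$, with equality only if $\phi$ is a rigid motion of $\Phi$.
\end{corollary}

This follows from the last three results. From now on $\delta$ is fixed, constants may depend on it, and $\nrm w_\infty\le\delta^{-3/4}$.

\begin{lemma}\label{lem-coord}
There are $\dd\ge0$ with $\int_\Omega\dd\le C\EE(w)$, a cutoff $\zeta:\Omega\to[0,1]$, and a smooth multivalued map $y$ near ${\rm supp}\,\zeta$, whose branches differ by elements of $\Gamma$, with the following properties. Write $\nabla y=R_\alpha(I+e')$ with $e'$ symmetric. Then $d\le C\dd$, and
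\[
1-\zeta+|\nabla\zeta|+|e|^2+1_{{\rm supp}\,\zeta}\big(|e'-e|+|\nabla^2y|^2+|\nabla y-R^x|^2\big)\le C\min(\dd,1),
\]
for the matching branch of $R^x$. The function $Z:=\zeta\exp(6i\alpha)$ is single valued and uniformly Lipschitz, and
\begin{equation}\label{compat}
\nabla Z=6i\curl(Ze')+O(\min(\dd,1)).
\end{equation}
\end{lemma}

\begin{proof}
Let $\dd_0(x)=\min_{G\in\GG_0}\int_{B(x,10)}N(w-W^G)$, and $\dd=\dd_0+1_{B(0,1)}*\dd_0$. By Lem.~\ref{lem-chain} and Thm.~\ref{thm-elastic}, $\int\dd\le C\EE(w)$. Let $\zeta=\rho*1_{\{\dd_0<c_0\}}$, with $c_0$ small.

If $G$ attains $\dd_0(x)$, then $|G-g_z|_x^2\le C\dd_0(x)$ for $|z-x|\le8$, by (\ref{bilip}). In particular $|e|^2\le C\dd_0$. If $\dd_0(x)<c_0$, each such $g_z$ has a unique representative close to $G$, and we set
\[
y(x')=\int\rho(z-x')g_z(x')\,dz,\qquad |x'-x|<7.
\]
Since $\Gamma$ is discrete, two such definitions differ locally by one element of $\Gamma$. Also $y-G=O(\dd_0(x)^{1/2})$ in $C^2$. Differentiation gives
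\[
(R^x)^T\nabla y(x)=I+e(x)+\mbox{(a skew matrix of size $O(\dd_0^{1/2})$)}+O(\dd_0).
\]
This proves the bounds where $\dd_0<c_0$, and they are trivial elsewhere. Finally, $\curl\nabla y=0$ gives $\nabla\alpha=\curl e'+O(|e'||\nabla\alpha|)$, which implies (\ref{compat}).
\end{proof}

\section{The Grain Boundary Energy}\label{sec-main}

In this section $o(1)$ refers to $\theta\to0$. Set
\[
L=|\log\theta|,\qquad H=L^4/\theta,\qquad \lambda=\exp\sqrt L,\qquad c_*=\frac{Y_0a_0}{8\pi}.
\]
A quantity is called \emph{negligible} if it is $O(L^{-p})$ for every $p$.

Fix a real $f_0\in C_c^\infty(1,2)$ with $\int f_0(r)^2dr/r=1$. Define a vector valued Schwartz function $K$ by $\widehat K(k)=f_0(|k|)Jk/(i|k|^2)$, and set $K_r=r^{-1}K(\cdot/r)$. Then
\begin{equation}\label{Knorm}
\nrm{K_r\cdot v}_2^2=|v|^2/4\pi\qquad\mbox{for } v\in\RR^2 .
\end{equation}
The first lemma says that no arrangement of dislocations costs less than separate dislocations of minimal length.

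\begin{lemma}\label{lem-cluster}
Let $x_i\in\RR^2$, $b_i\in\Lambda$ and $\chi_i\in\RR$, for $1\le i\le n$. Suppose that $n+\sum|b_i|\le L^C$, $|\chi_i|\le C$ and $|\chi_i-\chi_j|\le C|x_i-x_j|/H$. Then, up to a negligible error,
\[
\int_{\lambda^2}^{H/\lambda}\Big\|\sum_i\chi_iK_r(\cdot-x_i)\cdot b_i\Big\|_2^2\,\frac{dr}r\ge(1-o(1))\frac{a_0L}{4\pi}\Big\|\sum_i\chi_i^2b_i\Big\|_{\rm hex}.
\]
\end{lemma}

\begin{proof}
For $2\le k\le k_*:=\lfloor\sqrt L\rfloor-1$, the \emph{clusters of level $k$} are the components of the graph joining points at distance at most $\lambda^k$. They have diameter at most $n\lambda^k$. A cluster with total Burgers vector $v$ has \emph{weight} $t=\hex v/a_0$. This is an integer, and
\begin{equation}\label{weight}
|v|^2\ge a_0^2t,\qquad a_0t/2\le|v|\le a_0t .
\end{equation}

Let $\lambda_1=\exp(L^{1/4})$, let $2\le k<k_*$, and let $\lambda_1\lambda^k\le r\le\lambda^{k+1}/\lambda_1$. The following three changes have negligible effect on the integrand. We collapse each cluster of level $k$ to a point. We drop the cross terms between different clusters of level $k+1$. We make $\chi_i$ constant on each cluster of level $k_*$. By the triangle inequality for $\hex\cdot$, it is thus enough to treat one cluster of level $k_*$, of weight $T\ge1$, with $\chi_i=1$.

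Consider a cluster of level $k+1$ whose children, at level $k$, have weights $t_1\ge t_2\ge\cdots$. Put $t'=\sum_{i\ge2}t_i$. By (\ref{Knorm}), (\ref{weight}) and the triangle inequality, its contribution to the integrand is at least $a_0^2/4\pi$ times
\[
t_1(1-2t'/t_1)_+^2\ge(t_1+t')-5t'.
\]
Let $M_k\ge T$ be the total weight at level $k$, and let $M_k'$ be the sum of the numbers $t'$. The integrand is then at least
\begin{equation}\label{perscale}
\frac{a_0^2}{4\pi}\,T\,(1-5M_k'/M_k).
\end{equation}

It remains to control the mergers. Let $t_*=3M_2$. The function $\Psi(t)=t\log(t_*/t)$ increases on $[0,M_2]$, and $t\le\Psi(t)\le t\log t_*$ for integers $t$ in this interval. A parent has weight at most $s=t_1+t'$, and
\[
\sum_i\Psi(t_i)-\Psi(s)=\sum_it_i\log(s/t_i)\ge t'\log2 .
\]
Let $\Psi_k\ge1$ be the sum of $\Psi$ over the clusters of level $k$. Then $\Psi_k-\Psi_{k+1}\ge M_k'\log2$ and $\Psi_k\le M_k\log t_*$. Hence
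\[
\sum_k\frac{M_k'}{M_k}\le\frac{\log t_*}{\log2}\sum_k\log\frac{\Psi_k}{\Psi_{k+1}}\le C(\log L)^2 .
\]
There are $\sqrt L-O(1)$ levels, and each range of $r$ has logarithmic length $\sqrt L-2L^{1/4}$. Summing (\ref{perscale}) gives $(1-o(1))a_0^2TL/4\pi$, as required.
\end{proof}

Next we pass from the strain to the orientation. Put $e_\lambda=\rho_\lambda*e$ and $\mathcal O=\{|e_\lambda|\le\lambda^{-1/2}\}$. Apply (\ref{dual}) with $X=\rho_\lambda*(1_{\mathcal O}e_\lambda)$. Since $\nrm e_2^2\le C\EE(w)$, Jensen's inequality gives
\begin{equation}\label{primal}
\int_{\mathcal O}\QQ(e_\lambda)\le(1+C\lambda^{-1/2})\,\EE(w).
\end{equation}
Fix a smooth radial $\chi$ supported in the unit disc, with $\int\chi^2=1$. In this section a bar denotes convolution with $H^{-2}\chi^2(\cdot/H)$. Call $x$ \emph{calm} if
\[
D(x):=\int_{B(x,2H)}\dd\le L^7 .
\]

\begin{lemma}\label{lem-cell}
If $x$ is calm, there is $Z_0\in\mathbb C$ with $|Z_0|=1$ and
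\begin{equation}\label{rigid}
\int_{B(x,2H)}|Z-Z_0|^2\le CL^8D(x).
\end{equation}
In particular, $\alpha_H:=\frac16\arg\overline Z$ is defined modulo $\pi/3$ near $x$. At $x$, the field $\mathsf n:=\nabla\alpha_H-\curl\overline e$ satisfies
\begin{equation}\label{cell}
c_*L\hex{R_{\alpha_H}\mathsf n}\le(1+o(1))\,\overline{1_{\mathcal O}\QQ(e_\lambda)}+o(1)H^{-2}D ,
\end{equation}
uniformly in $w$ and $x$.
\end{lemma}

\begin{proof}
On any disc, Ne\v cas' inequality \cite{gr} bounds $\nrm{Z-{\rm mean}}_2$ by $C\nrm{\nabla Z}_{\dot H^{-1}}$, with a scale invariant constant. On $B(x,2H)$ we have $\nrm{Ze'}_2^2\le CD$. The remainder in (\ref{compat}) is bounded and has $L^1$ norm at most $CD$. The logarithmic bound on the Green's function shows that its squared $\dot H^{-1}$ norm is at most $C(D+LD^2)$. Since also $1-|Z|\le C\min(\dd,1)$, we get (\ref{rigid}). Rotating coordinates, assume $Z_0=1$, and set
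\[
\mathsf N=\int_{B(x,2H)}(|Z-1|^2+\dd)\le CL^8D\le CL^{15}.
\]

\emph{Burgers vectors.} Let $\zeta'$ be a smooth function of $Z$, equal to $1$ if $|Z-1|\le1/4$ and to $0$ if $|Z-1|\ge1/2$. On its support choose the branch with $|\alpha|<\pi/6$. Then $y$ is determined up to translations in $\Lambda$, and $B:=\zeta'(\nabla y-I)$ is single valued and uniformly Lipschitz. By Lem.~\ref{lem-coord},
\begin{equation}\label{linearize}
B=e+\tfrac16({\rm Im}\,Z)J+O(|Z-1|^2+\dd),\qquad\int_{B(x,2H)}|B|^2\le C\mathsf N .
\end{equation}
Since $Z$ is Lipschitz, the set $\{|Z-1|\ge1/4\}\cap B(x,3H/2)$ is covered by at most $C\mathsf N$ unit discs. Merge them into disjoint closed discs with total radius at most $C\mathsf N$, and keep those meeting $B(x,H+\lambda)$. Call their centers $x_i$. In $B(x,H+\lambda)$, $\curl B$ vanishes outside these discs. Its integral over the $i$th disc is the period of $y$ around the boundary circle, and so is a vector $b_i\in\Lambda$. Also $\sum|b_i|\le C\mathsf N$.

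We have $|\overline Z-1|\le CH^{-1}\mathsf N^{1/2}$ and $|\nabla\overline Z|\le CH^{-2}\mathsf N^{1/2}$ at $x$. Hence $\alpha_H=o(1)$ and $\nabla\alpha_H=\frac16\nabla\,{\rm Im}\,\overline Z+O(H^{-3}\mathsf N)$. Let $\chi_H=\chi((\cdot-x)/H)$ and $\chi_i=\chi_H(x_i)$. Taking the curl of (\ref{linearize}) yields
\begin{equation}\label{frank}
\mathsf n(x)=-H^{-2}\sum_i\chi_i^2b_i+O(H^{-3}L^CD).
\end{equation}
If there are no discs, (\ref{cell}) follows. Otherwise $\mathsf N\ge c$, so $D\ge cL^{-8}$ and negligible errors are $o(D)$.

\emph{Energy.} On $B(x,H)$ we have $|e_\lambda|\le CL^{7/2}/\lambda$, so this disc lies in $\mathcal O$. For a matrix field $f$ on $\RR^2$, let $\mathcal T_rf=\sum_l(K_r)_l*(\curl f)_l$. Its Fourier transform is $f_0(r|k|)\,t\cdot\widehat f(k)t$, where $t=Jk/|k|$. So $\mathcal T_r$ annihilates skew fields. By isotropy and (\ref{young}), $\QQ(X)\ge\frac12Y_0(t\cdot Xt)^2$, and Plancherel's theorem gives
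\[
\int\chi_H^2\QQ(e_\lambda)\ge\frac{Y_0}2\int_0^\infty\nrm{\mathcal T_r(\chi_He_\lambda)}_2^2\,\frac{dr}r .
\]
For $\lambda^2\le r\le H/\lambda$, the function $\mathcal T_r(\chi_He_\lambda)$ differs from $\sum\chi_iK_r(\cdot-x_i)\cdot b_i$ by a negligible amount in $L^2$. Indeed, the error in (\ref{linearize}) contributes $O(\mathsf N/r)$. The term containing $\nabla\chi_H$ contributes $O(\mathsf N^{1/2}r/H)$. Concentrating $\chi_H\,\rho_\lambda*\curl B$ at the points $x_i$ contributes $O(L^C\lambda/r)$. Lem.~\ref{lem-cluster} and (\ref{frank}) now give (\ref{cell}).
\end{proof}

We can now prove the main result. Let $\theta_j\to0$ be positive, let $\ell_j\ge\theta_j^{-3}$, and set $\TT^2=\RR^2/\mathbb Z^2$ and $\Omega_j=\ell_j\TT^2$. For $\phi\in H^2(\Omega_j)$ with mean $m$, and for $\omega\in L^1(\TT^2)$, define
\[
I_j(\phi)=\frac{E(\phi)-e_*|\Omega_j|}{\ell_j\theta_j|\log\theta_j|},\qquad I^\alpha(\omega)=\frac{Ya_0}{8\pi}\int_{\TT^2}\hex{R_\alpha D\omega},
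\]
with $I^\alpha(\omega)=\infty$ if $\omega\notin BV$. Given angles $\alpha_j\to\alpha_\infty$, we say that \emph{$\phi_j\to\omega$ relative to $\alpha_j$} if
\begin{equation}\label{conv}
\frac1{\theta_j}\inf_{c\in\RR^2}\big\|\phi_j-\Phi(R_{\alpha_j+\theta_j\omega(x)}\cdot+\,c)\big\|_{L^1(B(\ell_jx,1))}\longrightarrow0
\end{equation}
in measure as a function of $x\in\TT^2$. In words, near most points $\phi_j$ is a crystal with orientation $\alpha_j+\theta_j\omega+o(\theta_j)$.

\begin{theorem}\label{thm-main}
Assume (\ref{range}), with $\epsilon$ fixed and sufficiently small. All $\phi_j$ below have mean $m$.
\begin{enumerate}
\item[(a)] If $I_j(\phi_j)$ is bounded, then along a subsequence there are $\alpha_j\to\alpha_\infty$ and $\omega\in BV(\TT^2)$ such that $\phi_j\to\omega$ relative to $\alpha_j$.
\item[(b)] If $\phi_j\to\omega$ relative to $\alpha_j$, then $\liminf I_j(\phi_j)\ge I^{\alpha_\infty}(\omega)$.
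\item[(c)] For every $\omega\in BV(\TT^2)$ and every $\alpha_j\to\alpha_\infty$, there is a sequence $\phi_j\to\omega$ relative to $\alpha_j$ with $\lim I_j(\phi_j)=I^{\alpha_\infty}(\omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We often drop the index $j$. The proof has three steps.

\emph{Step 1: a bound on the orientation.} For (a) and (b) we may assume $\EE:=\EE(w)\le C\ell\theta L$. The replacement in Lem.~\ref{lem-bounded} changes $w$ by $O(\theta L/\ell)=o(\theta)$ in mean absolute value. It does not affect (\ref{conv}), so we assume $\nrm w_\infty\le\delta^{-3/4}$.

A covering argument shows that the $2H$-neighborhood of the non-calm points has area at most $CH^2\EE/L^7=o(\ell^2)$. So there is a smooth $\Xi:\Omega\to[0,1]$ that vanishes at the non-calm points, equals $1$ off this neighborhood, and satisfies $\int|\nabla\Xi|\le C\EE/(\theta L^3)$.

Covering the calm set by discs and using (\ref{rigid}), we find that $|Z-\overline Z|^2$ has integral at most $CL^8\EE=o(\theta^2\ell^2)$ over this set. Also $\av\dd=o(\theta^2)$. Thus, outside a vanishing fraction of $\Omega$, the field $w$ is within $o(\theta)$ of $W\circ g_x$ on $B(x,1)$, and the angle of $g_x$ is $\alpha_H(x)+o(\theta)$. By (\ref{bilip}), condition (\ref{conv}) is therefore equivalent to
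\begin{equation}\label{conv2}
\theta^{-1}\big(\alpha_H(\ell\,\cdot)-\alpha_j\big)\to\omega\quad\mbox{in measure},
\end{equation}
where differences of angles are taken in $(-\pi/6,\pi/6]$.

Let $f$ be smooth, with $f(t)=t$ for $|t|\le L^{3/2}$, support in $|t|\le4L^{3/2}$, and $|f'|,|f''|\le1$. For arbitrary angles $\alpha_j\to\alpha_\infty$ set
\[
v=\theta\,\Xi f\big((\alpha_H-\alpha_j)/\theta\big).
\]
Then $\nabla v=\Xi f'\mathsf n+\curl(\Xi f'\overline e)+\mathsf r$, where
\[
|\mathsf r|\le C(\theta L^{3/2}+|\overline e|)|\nabla\Xi|+C\theta^{-1}\Xi|\overline e|\big(|\mathsf n|+|\nabla\overline e|\big).
\]
At calm points $|\overline e|\le CL^{7/2}/H=C\theta L^{-1/2}$. Next, $\int\Xi|\mathsf n|\le C\EE/L$ by (\ref{cell}) and (\ref{primal}). Finally, $\int|\overline e||\nabla\overline e|\le C\EE/H$. Together these give $\int|\mathsf r|\le C\EE L^{-3/2}=o(\ell\theta)$. Where $f'\ne0$ we have $\alpha_H=\alpha_\infty+o(1)$. Hence (\ref{cell}) and (\ref{primal}) also give
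\[
c_*L\int\Xi|f'|\hex{R_{\alpha_\infty}\mathsf n}\le(1+o(1))\EE .
\]
Moreover $\nrm{\overline e}_2\le C\EE^{1/2}=o(\ell\theta)$. For the rescaled function $v_j=\theta^{-1}v(\ell\,\cdot)$ on $\TT^2$, we conclude that
\begin{equation}\label{bv}
\nabla v_j=\mathsf p_j+\curl\mathsf q_j,\quad\nrm{\mathsf q_j}_2\to0,\quad\frac{Ya_0}{8\pi}\int\hex{R_{\alpha_\infty}\mathsf p_j}\le I_j(\phi_j)+o(1).
\end{equation}
On $\TT^2$, the operator $\Delta^{-1}\dv$ is compact on $L^1$, and $\Delta^{-1}\dv\curl$ is bounded on $L^2$. So $v_j-\av v_j$ is precompact in $L^1$.

\emph{Step 2: proof of (a) and (b).} In case (b), $v_j\to\omega$ in measure by (\ref{conv2}), and hence in $L^1$. By (\ref{bv}), $\mathsf p_j\to D\omega$ in distributions. Lower semicontinuity of the total variation gives (b).

For (a), apply $\Delta^{-1}\dv$ to (\ref{compat}) on $\Omega$. This gives
\[
\av|Z-\av Z|\le C(\EE+\EE^{1/2})/\ell\le C\theta L.
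\]
Hence there are angles $\alpha_j$, convergent along a subsequence, such that $|\alpha_H-\alpha_j|\le\theta L^{3/2}$ outside a vanishing fraction of $\Omega$. For this choice, $v_j$ equals the left side of (\ref{conv2}) outside a set of vanishing measure. Along a further subsequence, $v_j-\av v_j\to\omega$ in $L^1$, and $\omega\in BV$ by (\ref{bv}). Replacing $\alpha_j$ by $\alpha_j+\theta\av v_j$ gives (\ref{conv2}).

\emph{Step 3: proof of (c).} Functions that are constant on the cells of a triangulation are dense in $BV$ for $L^1$ convergence together with convergence of $I^{\alpha_\infty}$. This follows from the coarea formula, polygonal approximation and Reshetnyak's theorem \cite{afp}. By a diagonal argument and (b), it suffices to prove the upper bound for such an $\omega$. Constants may now depend on $\omega$. We take $\alpha_j=0$; in general, replace $W$ by $W\circ R_{\alpha_j}$.

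On each dilated triangle, let $y$ be a rigid motion with angle $\theta\omega$. We modify $y$ near each edge. Let $s,n$ be coordinates along the unit tangent $t$ and normal $\nu$, and let $g_\pm$, with linear parts $R_\pm$, be the motions on $\pm n>0$. Choose shortest vectors $b_1,b_2\in\Lambda$ and $n_1,n_2\ge0$ with
\[
(R_+-R_-)t=n_1b_1+n_2b_2,\qquad a_0(n_1+n_2)=\theta|\omega_+-\omega_-|\hex\nu+O(\theta^2).
\]
Place dislocations $p$ of type $i$, with spacing $1/n_i$, on the line $n=(i-1)/\theta$. They are at mutual distance at least $c/\theta$.

Recall Volterra's displacement field with Burgers vector $\pm b_i$ \cite{hl}. Its gradient is homogeneous of degree $-1$, and $\QQ$ of its strain has integral $Y_0a_0^2/8\pi$ over the unit circle. Fix a smooth map $u_i:\RR^2\setminus\{0\}\to\RR^2/\Lambda$ that equals this field near $0$ and vanishes for $|s|\ge1$ and for $n\le-1$. For $n\ge1$ let it be a function of $s$ alone that passes from $0$ to $b_i$. The sign of the Burgers vector is chosen to make this possible. For $n\le3/\theta$ set
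\[
y=g_-+\sum_pu_{i(p)}(\theta(x-p))\pmod\Lambda .
\]
In the band $2/\theta\le n\le3/\theta$, the choice of $n_1,n_2$ makes a branch of $y-g_+$ bounded, with $k$th derivatives $O(\theta^k)$. We interpolate to $g_+$ across this band.

The resulting strips are disjoint outside discs of radius $C/\theta$ about the vertices. Let $r$ be the minimum of $1/\theta$ and the distance to the nearest dislocation. In the strips, $|\nabla^k(y-{\rm id})|\le Cr^{-k}$ for $k\ge1$. Define $w(x)=V_{\nabla y(x)}(y(x))$, cut off smoothly to zero on the vertex discs and on $\{r\le C\}$. The cutoff region has area $O(\theta^{-2}+\ell\theta)=O(\ell\theta)$, and $g(w)$ is bounded there. Elsewhere the chain rule gives
\[
g(w)=g_0(\nabla y,y)+g_1(\nabla y,y)[\nabla^2y]+O(r^{-3}),
\]
with no error outside the strips. Here $g_0(F,\cdot)$ is periodic with mean $\WW(F)$. The function $g_1(F,\cdot)$ is periodic and odd, because $V_F$ is even, so it has mean zero.

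Expand $g_0$ and $g_1$ in Fourier series in $y$. Insert a smooth cutoff, and integrate each nonconstant term by parts twice, using that $\nabla y$ is close to $I$. The new integrands are $O(r^{-3})$ in the strips and vanish outside them, except near the cutoff region. They contribute $O(\ell\theta)$. Hence $\EE(w)=\int\WW(\nabla y)+O(\ell\theta)$, the integral being over the complement of the cutoff region.

By Lem.~\ref{lem-crystal}(iii), each dislocation contributes $Y_0a_0^2L/8\pi+O(1)$ to this integral, and the rest of the strips contributes $O(\ell\theta)$. Counting dislocations, we obtain
\[
\EE(w)=c_*\ell\theta L\int_{\TT^2}\hex{D\omega}+O(\ell\theta).
\]
It remains to fix the mass. Outside a set of area $O(\ell/\theta)$, $w$ is an exact crystal on each triangle. So $\av w=O(1/(\ell\theta))=o(\theta)$, and the Euler--Lagrange expression of $g$ at $w$ has $L^1$ norm $O(\ell/\theta)$. Subtracting $\av w$ therefore changes $\EE$ by $O(\theta^{-2})=O(\ell\theta)$. The resulting fields satisfy (\ref{conv}).
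\end{proof}

\begin{corollary}
The least energy per unit length of a straight boundary between two grains with misorientation $\theta$, in the sense of (\ref{conv}), is given by (\ref{RS}). If its normal makes an angle $\varphi\in[0,\pi/3]$ with a nearest neighbor direction, then $\hex\nu=\cos\varphi+\sin\varphi/\sqrt3$. As $\epsilon\to0$, $Ya_0/8\pi=(4/\sqrt3)A^2\epsilon\,(1+o(1))$.
\end{corollary}

\begin{proof}
Let $\omega$ be the indicator function of a strip. Apply (b) and (c), with $\alpha_\infty$ chosen to give the required inclination, and use (\ref{young}).
\end{proof}

\begin{rem}
Let $\phi_j(t)$ solve (\ref{mpfc}), with any $\beta\ge0$ and with zero initial velocity if $\beta>0$. The mean is conserved, and the pseudo energy law \cite{blww} gives $E(\phi_j(t))\le E(\phi_j(0))$. Suppose $I_j(\phi_j(0))$ is bounded. Then at arbitrary times $t_j$, a subsequence of $\phi_j(t_j)$ converges to a low angle polycrystal $\omega$, and $I^{\alpha_\infty}(\omega)\le\limsup I_j(\phi_j(0))$.
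\end{rem}

\section{Conclusions}\label{sec-concl}

We have derived the Read--Shockley law, with its constant and its dependence on inclination, from the PFC energy alone. The result is two-dimensional and requires small $\epsilon$. The lower bound on $b^2$ in (\ref{range}) comes from the method, and the condition $\ell\ge\theta^{-3}$ has not been optimized. We have not identified the next term, of order $\theta$, which contains the core energy, or the law of motion of the boundaries.

\appendix

\section{Tools for the Helmholtz Equation}\label{app-tools}

A \emph{local polynomial} is a finite sum of maps $w\mapsto\int w(x-y_1)\cdots w(x-y_i)\,d\nu(y)$, where $i\ge0$ and the measure $\nu$ has finite absolute moments of all orders. Let $\Pi$ be a smooth radial function, equal to $1$ near the unit circle and supported in $0.95\le|k|\le1.05$. Set
\[
u=\Pi(D)w,\qquad p(s)=(s-3)(s-4),\qquad f(u)=u^2-2Au-6A^2 .
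\]

\begin{lemma}\label{lem-sos}
There are local polynomials $Q$ of degree three and $S=(S_0,S_1)$ of degree two such that, on every torus,
\begin{equation}\label{sos}
\av P(w)=\av P(U)+\av\big(|S(w)|^2+\LL w\,Q(w)\big).
\end{equation}
Both $Q$ and $|S|^2$ commute with rigid motions, and $S$ vanishes on $M$. Moreover $S_0(w)=q(-\Delta)p(-\Delta)f(u)$, with $q$ smooth and positive on $[0,4.41]$.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to a term $\av(\LL w\,Q(w))$. We have $w-u=m_0(D)\LL w$, where $m_0=(1-\Pi)/(1-|k|^2)$ has an integrable, rapidly decaying kernel. Hence $\av P(w)\approx\av P(u)$.

Define
\[
G(s)=\Big(\frac32+\frac\tau2s(4-s)\Big)\frac{p(s)^2}{p(s)^2+p(4-s)^2}.
\]
Then $G(0)=\frac32$, $G(1)=\frac32(1+\tau)$, and $G(s)+G(4-s)=\frac32+\frac\tau2s(4-s)$. The first factor is positive on $[0,4.41]$, which contains $|k|^2$ for all frequencies $k$ of $u^2$. Choose a smooth bump $0\le z\le1$ with $z(0)=1$ and narrow support. As $\tau<\frac32$, we may write $G-\tau z^2=4q^2p^2$ on $[0,4.41]$, with $q>0$. Let $\partial=\partial_1+i\partial_2$. We claim that
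\begin{equation}\label{cross}
\av u^4\approx\av\big(u^2\,(G-\tau z^2)(-\Delta)u^2\big)+\tau\av\big|z(-\Delta)(\partial u)^2\big|^2 .
\end{equation}

Consider frequencies with $l_1+l_2+l_3+l_4=0$, and put $s_i=|l_1+l_{i+1}|^2$ for $i=1,2,3$. We compute modulo the ideal of smooth functions generated by the $|l_i|^2-1$. Then $s_1+s_2+s_3\equiv4$ and $l_1\cdot l_2\equiv l_3\cdot l_4\equiv s_1/2-1$, and similarly for the other pairs. The Gram determinant of $l_1,l_2,l_3$ vanishes in the plane, which gives $s_1s_2s_3\equiv0$. In complex notation,
\[
{\rm Re}(l_1l_2\bar l_3\bar l_4)=(l_1\cdot l_3)(l_2\cdot l_4)+(l_1\cdot l_4)(l_2\cdot l_3)-(l_1\cdot l_2)(l_3\cdot l_4)\equiv1-\tfrac12s_2s_3 .
\]
So three times the symmetrized symbol of the right side of (\ref{cross}) is congruent to the cyclic sum of $G(s_1)-\frac\tau2z(s_1)^2s_2s_3$. On the plane $s_1+s_2+s_3=4$, this sum equals $3$ on each line $s_i=0$. It therefore differs from $3$ by a smooth multiple of $s_1s_2s_3$. A symbol in the ideal, cut off to the spectrum of $u$, gives a term $\av(\LL w\,Q(w))$. This proves (\ref{cross}).

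Set $S_1=\frac12\sqrt\tau\,z(-\Delta)(\partial u)^2$, and define $S_0$ as in the statement. Any smooth function of $-\Delta$ acts on $u$ as its value at $1$, up to a multiplier applied to $\LL u$. Expanding $\av S_0^2$ and using (\ref{cross}), we get
\[
\av|S|^2\approx\av\Big(\tfrac14u^4-AG(1)u^3+A^2\big(G(1)-3(\tfrac32-\tau)\big)u^2\Big)+{\rm const}.
\]
By (\ref{param}), the right side is $\av P(u)+{\rm const}$. The frequencies of $f(U)$ have $|k|^2\in\{3,4\}$, and $(\partial U)^2$ has mean zero. Thus $S$ vanishes on $M$, which identifies the constant. Finally, average $Q$ over rotations.
\end{proof}

\begin{lemma}\label{lem-helm}
Let $v$ be a real, polynomially bounded solution of $\LL v=0$ on $\RR^2$.
\begin{enumerate}
\item[(i)] If $p(-\Delta)v^2=0$, then $v=0$.
\item[(ii)] If $p(-\Delta)f(v)=0$, then $v\in M$.
\item[(iii)] If $p(-\Delta)((U-A)v)=0$, then $v$ is tangent to $M$ at $U$.
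\end{enumerate}
\end{lemma}

\begin{proof}
Fix a radial Schwartz function $\psi>0$ with $\int\psi=1$ and spectrum in $|k|\le1/2$. In case (i), $\psi*v^2=0$, so $v=0$.

In case (ii), $\psi*v^2=6A^2$, so $v$ is bounded by interior estimates. The transform $\widehat v$ is a distribution on the unit circle. Let $l$ and $l'\ne\pm l$ lie in its support. The sum map of two unit vectors is a local diffeomorphism at $(l,l')$, and $l+l'$ has no other decomposition except $(l',l)$. So $l+l'$ lies in the spectrum of $v^2$, which forces $|l+l'|^2\in\{1,3\}$. Hence, after a rotation, the bounded function $v$ equals $\sum_j(a_je^{ik_j\cdot x}+{\rm c.c.})$. The equation gives $\sum|a_j|^2=3A^2$ and $a_1a_2=A\bar a_3$, with its cyclic versions. Thus $|a_j|=A$ and $a_1a_2a_3=A^3$, which means that $v$ is a translate of $U$.

In case (iii), for all but finitely many unit vectors $l$, the transform of $(U-A)v$ near $k_1+l$ is a single translate of $A\widehat v$, and it must vanish there. So $v$ is a finite sum $\sum_lP_l(x)e^{il\cdot x}$ with polynomials $P_l$. If $l\notin\{\pm k_j\}$, the frequency $k_1+l$ shows that $P_l=0$. Write $P_j$ for $P_{k_j}$. The frequency $-k_3$ gives $P_1+P_2=\bar P_3$, and cyclically. Hence $P_j=i\beta_j$ with $\beta_j$ real and $\sum\beta_j=0$. Now $\LL v=0$ gives $k_j\cdot\nabla\beta_j=\Delta\beta_j=0$, so $\beta_j=c_j+t_jk_j\cdot Jx$. Since $\sum\beta_j=0$, the $t_j$ are equal and $\sum c_j=0$. This describes an infinitesimal rigid motion of $U$.
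\end{proof}

\section{Proof of the Elastic Energy Inequality}\label{app-elastic}

Constants are again independent of $\delta$ unless marked, and $\nrm w_\infty\le\delta^{-3/4}$. Let $\psi$ be as in the last proof. By Lem.~\ref{lem-sos} and $\av w=\av\LL w$, we have $\EE(w)=\int_\Omega h(w)$, where
\[
h(w)=\frac{(\LL w)^2}{2\delta^2}+\LL w\,(Q(w)-\mu)+|S(w)|^2+{\rm const}.
\]
A function with the periods of $W^G$ has no nonzero frequency in $|k|\le3/4$. Hence $\psi*h(W^G)\equiv\WW(\nabla G)$.

\begin{lemma}\label{lem-rigid}
For each $c_1>0$ there is $C$ such that the following holds for small $\delta$. If $G=G_0$ attains $d_X(0)$ and $\eta=w-W^G$, then
\[
d_X(0)\le c_1\int\langle x\rangle^{-8}N(\eta)+C\int(\psi*\rho)\Big(\frac{(\LL\eta)^2}{4\delta^2}+|S_0(w)-S_0(W^G)|^2\Big).
\]
\end{lemma}

\begin{proof}
Suppose this fails along a sequence with $\delta\to0$ and $C\to\infty$. After rigid motions we may assume $W^G\to U$. Let $D=\int\langle x\rangle^{-8}N(\eta)$, which is positive. Put $t=D^{1/2}$ if $D\le1$, and $t=D^{1/4}$ otherwise. Then $\eta/t$ is bounded in $L^2(\langle x\rangle^{-8}dx)$.

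The last integral in the statement is $o(D)$, and $D/t^2\le C\delta^{-3/2}$. So $\LL\eta/t\to0$ in $L^2_{\rm loc}$. By interior estimates, a subsequence of $\eta/t$ converges locally uniformly to a polynomially bounded $v$ with $\LL v=0$. The functions $\Pi(D)\eta/t$ are $O(\langle x\rangle^4)$ and also converge to $v$. Since $d_X(0)>c_1D$, $v$ does not vanish identically on $B(0,2)$. Furthermore, $(S_0(w)-S_0(W^G))/D^{1/2}\to0$ in $L^2_{\rm loc}$. We may assume that $t$ converges in $[0,\infty]$.

If $t\to\infty$, then $p(-\Delta)v^2=0$, contradicting Lem.~\ref{lem-helm}(i). If $t\to t_0\in(0,\infty)$, then $U+t_0v\in M$ by Lem.~\ref{lem-helm}(ii). So $d_X(0)\to0$, which contradicts $d_X(0)>c_1D$. If $t\to0$, then $v$ is tangent to $M$ by Lem.~\ref{lem-helm}(iii). But the optimality of $G$ makes $v$ orthogonal to the tangent space in $L^2(B(0,2))$. This is again a contradiction.
\end{proof}

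\begin{lemma}\label{lem-flux}
For each $G\in\GG_X$ there is a smooth vector field $\Theta^G$, depending only on $w$ and $W^G$ and covariant under translations, with
\[
\dv\Theta^G=\psi*\big(h'(W^G)(w-W^G)\big).
\]
If $G'\in\GG_{X'}$ is a representative attaining $|G-G'|_x$, then
\begin{equation}\label{flux}
\begin{split}
&\big|\Theta^G(x)-\Theta^{G'}(x)-D\WW(\nabla G)^T\big(G'(x)-G(x)\big)\big|\\
&\qquad\le o(1)\Big(|G-G'|_x^2+\int\langle x'-x\rangle^{-8}(w-W^{G'})^2dx'\Big)+C_\delta|X-X'|^2 .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
\emph{The linearization is small.} We have
\[
h'(W)\eta=T\LL\eta+\LL W\,Q'(W)\eta+2\,{\rm Re}\big(\overline{S(W)}\cdot S'(W)\eta\big),
\]
where $T=\delta^{-2}\LL W+Q(W)-\mu$. By Lem.~\ref{lem-crystal}, $T=O(1)$ and $\LL W,S(W)=o(1)$ in every $C^k$. The Euler--Lagrange equation then gives $\LL T=o(1)$. Since $T$ has the symmetries of $W$, it follows that $T=tU(\kappa\,\cdot)+o(1)$ for some bounded $t$.

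Criticality under dilation gives $\psi*(h'(W)(x\cdot\nabla W))=0$. As $\LL(x\cdot\nabla W)=2\Delta W+x\cdot\nabla\LL W$, evaluation at $0$ yields $\av(T\Delta W)=o(1)$. Hence $t=o(1)$, and $T=o(1)$ in every $C^k$.

\emph{The flux.} Let $\mathsf k(x,x')$ be the kernel of $\eta\mapsto\psi*(h'(W^G)\eta)$. It is jointly periodic and decays rapidly in $x-x'$. By the previous paragraph and the choice of $\eta_0$, it is $o(1)$ in every Schwartz seminorm in $x-x'$, together with its derivatives. The Euler--Lagrange equation says that $\int\mathsf k(x,x')\,dx=0$.

Let $\widehat{\mathsf k}(l,x')$ be the Fourier transform of $\mathsf k(x'+\cdot,x')$. It is supported in $|l|\le1/2$. Define a vector kernel $\mathsf m(x,x')$ by
\[
\widehat{\mathsf m}(l,x')=-i\,\Pi_0(l)\int_0^1(\nabla_l\widehat{\mathsf k})(tl,x')\,dt ,
\]
where the radial cutoff $\Pi_0$ equals $1$ for $|l|\le1/2$ and is supported in $|l|\le3/4$. Then $\dv_x\mathsf m=\mathsf k$, and $\mathsf m$ is $o(1)$ in the same sense. Let $\mathcal F^G$ be the operator with kernel $\mathsf m$, and set $\Theta^G=\mathcal F^G(w-W^G)$. The construction commutes with rigid motions.

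\emph{Dependence on $G$.} Let $\dot G$ be an affine variation of $G$, and $\dot W$ the corresponding variation of $W^G$. We claim that
\begin{equation}\label{stress}
\mathcal F^G\dot W=D\WW(\nabla G)^T\dot G .
\end{equation}
Choose the origin so that $G(0)=0$. The operator $\mathcal F^G$ maps periodic functions to periodic functions with spectrum in $|l|\le3/4$, that is, to constants. So for constant $\dot G$ we have $\mathcal F^G\dot W=\Sigma^T\dot G$ for some matrix $\Sigma$. For linear $\dot G$, the same argument shows that $\mathcal F^G\dot W-\Sigma^T\dot G$ is constant. In this case $\dot W$ is even, so $\mathcal F^G\dot W$ is odd and the constant is zero. Taking the divergence gives $\Sigma=D\WW(\nabla G)$.

Now write
\[
\Theta^G-\Theta^{G'}=\mathcal F^G(W^{G'}-W^G)+(\mathcal F^G-\mathcal F^{G'})(w-W^{G'}).
\]
Use the rotation angle, the value $G(x)$ and the matrix $X$ as coordinates for $G$. In these coordinates, $W^{G'}-W^G$ differs from its linearization by at most
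\[
\langle\,\cdot-x\rangle^2\big(C|G-G'|_x^2+C_\delta|X-X'|^2\big).
\]
The kernel of $\mathcal F^G-\mathcal F^{G'}$ at $(x,x')$ is bounded by
\[
\langle x'-x\rangle^{-8}\big(o(1)|G-G'|_x+C_\delta|X-X'|\big).
\]
So (\ref{stress}) and Young's inequality give (\ref{flux}).
\end{proof}

{\em Proof of Theorem \ref{thm-elastic}.}
Let $W_z=W^{G_z}$ and $\eta_z=w-W_z$. Taylor's formula gives $h(w)=h(W_z)+h'(W_z)\eta_z+\mathcal R_z$, where
\[
\begin{split}
\mathcal R_z={}&\frac{(\LL\eta_z)^2}{2\delta^2}+\LL\eta_z\,\big(Q(w)-Q(W_z)\big)+|S(w)-S(W_z)|^2\\
&+\LL W_z\,\big(Q(w)-Q(W_z)-Q'(W_z)\eta_z\big)\\
&+2\,{\rm Re}\,\overline{S(W_z)}\cdot\big(S(w)-S(W_z)-S'(W_z)\eta_z\big).
\end{split}
\]
We have $\LL W_z,S(W_z)=o(1)$ and $\delta^2\eta_z^6\le C\delta^{1/2}\eta_z^4$. So, for a fixed positive measure $\nu$ with all moments finite,
\[
\mathcal R_z\ge\frac{(\LL\eta_z)^2}{4\delta^2}+|S_0(w)-S_0(W_z)|^2-o(1)\,\nu*N(\eta_z).
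\]
Convolve the Taylor formula with $\psi$, multiply by $\rho(z-x)$, and integrate over $z\in\RR^2$ and $x\in\Omega$. Apply Lem.~\ref{lem-rigid} at each $z$, with $c_1$ small enough that Lem.~\ref{lem-chain} absorbs the first term on its right side. This gives
\[
\EE(w)\ge\int_\Omega\WW(\nabla G_z)\,dz+\int_\Omega\!\int\rho(z-x)\dv\Theta^{G_z}(x)\,dz\,dx+c\int_\Omega d_X-C_\delta\nrm{\nabla X}_2^2 .
\]
The field $\int\rho(z-x)\Theta^{G_z}(x)\,dz$ is periodic in $x$, so its divergence has integral zero. Since $\int\nabla\rho=0$, the double integral above equals
\[
\int_\Omega\!\int\nabla\rho(z-x)\cdot\big(\Theta^{G_z}-\Theta^{G_x}\big)(x)\,dz\,dx .
\]
By (\ref{flux}) and Lem.~\ref{lem-chain}, this differs from
\[
\mathcal I:=-\int_\Omega\!\int\nabla\rho(z-x)\cdot D\WW(\nabla G_x)^T\big(G_z(x)-G_x(x)\big)\,dz\,dx
\]
by at most $o(1)\int d_X+C_\delta\nrm{\nabla X}_2^2$. Hence, for small $\delta$,
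\begin{equation}\label{master}
\EE(w)\ge\int_\Omega\WW(\nabla G_z)\,dz+\mathcal I+\frac c2\int_\Omega d_X-C_\delta\nrm{\nabla X}_2^2 .
\end{equation}
For $X\equiv0$ the first two terms vanish, because $\WW=0$ and $D\WW=0$ on $SO(2)$. This proves the first assertion.

For the second, fix $\delta$, and let constants depend on it. Take the representative of $G_z$ closest to $g_z$ at $z$, and write
\[
G_z(x)=g_z(z)+R^z\big(s_z+R_{\beta_z}(I+X(z))(x-z)\big).
\]
By (\ref{bilip}), $|s_z|+|\beta_z|+|X(z)|\le Cq(z)$, where $q:=(d+|X|^2)^{1/2}$. Put $\sigma=\mathbb CX$. Lem.~\ref{lem-crystal}(iii) gives $D\WW(\nabla G_x)=R^x\sigma(x)+O(|X|q)$. For $|z-x|\le1$,
\[
(R^x)^T\big(G_z(x)-G_x(x)\big)=t_{xz}+s_z-s_x+\big(\beta_zJ+X(z)\big)(x-z),
\]
up to an error $O(q(x)^2+q(z)^2+|g_x-g_z|_x^2)$. This is Taylor's formula when these quantities are small, and is trivial otherwise. In $\mathcal I$, these errors contribute $O(\nrm X_\infty\nrm q_2^2)$.

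By (\ref{strain}), the term $t_{xz}$ contributes $\int\sigma:e$. The term $s_x$ contributes zero. In the remaining terms, replace $\sigma(x)$ by $\sigma(z)$, at a cost $O(\nrm{\nabla X}_2\nrm q_2)$, and integrate in $x$ first. Then $s_z$ contributes zero, $\beta_zJ$ contributes zero because $\sigma$ is symmetric, and $X(z)$ contributes $-\int\sigma:X=-2\int\QQ(X)$. Finally, $\WW(\nabla G_z)=\QQ(X(z))+O(|X|^3)$ and $\nrm q_2^2\le C\EE(w)+\nrm X_2^2$. Substitution in (\ref{master}) gives (\ref{dual}).
\endproof

\end{document}
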